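\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}

\title{The Carlson--Toledo conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a K\"ahler group with an infinite linear representation over a field of positive characteristic has non-zero second real cohomology. This settles the Carlson--Toledo conjecture for all groups that are linear in positive characteristic. The proof shows that the canonical form of a pluriharmonic map to a Bruhat--Tits building in positive characteristic has zero area on every sphere. We also deduce that an infinite projective group which is linear in positive characteristic, and has real cohomological dimension less than four, is virtually a surface group.
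\end{abstract}

\maketitle

\section{Introduction}

A group is \textit{K\"ahler} (resp. \textit{projective}) if it is the fundamental group of a compact K\"ahler (resp. smooth complex projective) manifold. Most of the known restrictions on these groups come from Hodge theory in degree one; see \cite{ABCKT}. In degree two, Carlson and Toledo conjectured that every infinite K\"ahler group has a finite index subgroup with non-zero second real cohomology (see \cite{Kol,KKM}).

Reznikov proved the conjecture for groups without property (T) and for groups with a non-rigid irreducible complex representation \cite{Rez}. Klingler, Koziarz and Maubon treated several classes of variations of Hodge structure \cite{KKM}, and Klingler studied the weaker inequality $b_2+b_4>0$ for groups with an unbounded complex representation \cite{Kli}. For projective groups, unbounded irreducible representations over local fields of characteristic zero can be handled by combining Reznikov's argument with the integrality theorem of Esnault and Groechenig \cite{EG}.

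These results rest on the hard Lefschetz theorem for unitary or complex local systems, or on the geometry of period domains. Neither tool is available for coefficients of positive characteristic. Nor can one change coefficients: as higher rank lattices over function fields show, an infinite linear group in positive characteristic may have property (T) and no infinite complex linear image. Representations of this kind have been studied by Deng and Yamanoi, who constructed their Shafarevich morphisms \cite{DY}. For rank two representations one can use the factorisation of actions on trees through curves \cite{GS}. We know of no earlier result on the conjecture that applies to them in arbitrary rank.

\begin{theorem}\label{thmMain}
Let $G$ be a K\"ahler group which has a representation with infinite image over a field of positive characteristic. Then $H^2(G;\RR)\neq0$.
\end{theorem}

No passage to a finite index subgroup is needed, and the class is explicit. Let $X$ be a compact K\"ahler manifold and let $\rho$ be an absolutely irreducible representation of $\pi_1(X)$ over a non-archimedean local field. The pluriharmonic map of Gromov and Schoen gives a multivalued holomorphic one-form $\{\alpha_1,\dots,\alpha_N\}$ on $X$, and hence the \textit{canonical form}
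\[
\omega_\rho=\sum_{i}\re\alpha_i\wedge\im\alpha_i .
\]
This continuous, closed, semipositive $(1,1)$-form plays a central role in work on the Shafarevich conjecture \cite{Kat,Eys}. Unlike the K\"ahler form of a Hermitian symmetric space, it is not defined by pulling back a form from the target of the harmonic map. Our key result is that its class nevertheless comes from the fundamental group.

\begin{theorem}\label{thmAsph}
Let $X$ be a compact K\"ahler manifold and let $\rho$ be an absolutely irreducible representation of $\pi_1(X)$ over a local field of positive characteristic. Then $[\omega_\rho]$ vanishes on $\pi_2(X)$. Equivalently, it lies in the subspace $H^2(\pi_1(X);\RR)\subset H^2(X;\RR)$.
\end{theorem}

\begin{corollary}\label{corHigher}
If the $\alpha_i$ span a space of dimension $r$ at some point of $X$, then $H^{2j}(\pi_1(X);\RR)\neq0$ for $0\leq j\leq r$.
\end{corollary}

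It is an open question whether infinite K\"ahler groups of cohomological dimension less than four are virtually surface groups; see \cite[Question 1.1]{BM}. Theorem \ref{thmAsph} answers it for projective groups that are linear in positive characteristic.

\begin{theorem}\label{thmLow}
Let $G$ be an infinite projective group which is linear over a field of positive characteristic. If $H^4(G_0;\RR)=0$ for all finite index subgroups $G_0\leq G$, then $G$ is virtually the fundamental group of a closed Riemann surface.
\end{theorem}

We make no claim about either problem for groups without infinite representations in positive characteristic.

To prove Theorem \ref{thmAsph}, we approximate a multiple of $\im\alpha$ by the differential of a map from the spectral variety to the circle. We then twist $\rho$, to arbitrarily high precision, by the corresponding rank one local system on the spectral variety. Over a sphere the twisted system must be trivial, and a computation with determinant lines turns this into the vanishing of the area.

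Twisting by local systems on a spectral curve is an idea from the theory of spectral networks \cite{GMN}, which was related to buildings in \cite{KNPS}. We can reach high precision because the gradient flow of the real part of a holomorphic function preserves its imaginary part. A related principle for holomorphic Lagrangians appears in \cite{SV}. The determinant lines are those of \cite{ADK}. No results from these four papers are used in the proofs.

\subsection*{Structure:}
In Section \ref{secNorms} we split a harmonic norm near an arbitrary point. In Section \ref{secCircle} we construct the maps to the circle. In Section \ref{secControl} we make the local splittings compatible with such a map to high precision. We prove Theorem \ref{thmAsph} in Section \ref{secSphere}, and the remaining results in Section \ref{secCons}.

\begin{notation*}
In Sections \ref{secNorms} to \ref{secSphere}, $X$ is a connected compact K\"ahler manifold, $K=\FF((\varpi))$ with $\FF$ finite and $|\varpi|=e^{-1}$, and $\rho:\pi_1(X)\to\GL(V)$ is absolutely irreducible, with $\dim_KV=N$. We also write $V$ for the associated local system, whose fibres over a small ball we identify. All norms on $V$ are ultrametric. They induce norms on exterior powers and on endomorphisms.
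\end{notation*}

\section{Local splittings of harmonic norms}\label{secNorms}

The norms on $V$ form the enlarged Bruhat--Tits building of $\GL(V)$, and any two of them have a common orthogonal basis \cite{GI}. This building is the product of $\RR$ with the building of $\mathrm{PGL}(V)$. Since $\rho$ is irreducible, it fixes no point at infinity of the second factor. We can therefore use the following result.

\begin{theorem}[{\cite{GS,KS}; see also \cite{Eys,DM}}]\label{thmGS}
The local system $V$ carries a locally Lipschitz family of norms $\|\cdot\|_x$, $x\in X$, with the following property. There is a closed set $\Sigma\subset X$ of Hausdorff codimension at least two such that, near each point outside $\Sigma$, some flat basis $v_1,\dots,v_N$ is orthogonal for all $\|\cdot\|_x$ and the functions $\psi_i(x)=\log\|v_i\|_x$ are pluriharmonic.
\end{theorem}

Put $\alpha_i=2\partial\psi_i$ and $\xi_i=\re\alpha_i=d\psi_i$. The elementary symmetric functions of the $\alpha_i$ are bounded, so they extend holomorphically across $\Sigma$. Thus the unordered tuple $\{\alpha_i(x)\}$ is defined and continuous on all of $X$. We call its members, counted with multiplicity, the \textit{sheets}. They sweep out a compact Lagrangian analytic subset $L\subset T^*X$, the \textit{spectral variety}. Let $C_0=\max|\xi_i|$. Along a path of length $\ell$, the norm of a flat vector changes by a factor of at most $e^{C_0\ell}$.

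Near a point $x_0$ we group the sheets into \textit{clusters} according to their values at $x_0$. We use $i,j$ for sheets and $p,q,m$ for clusters. The sum $\xi_p=\sum_{i\in p}\xi_i$ is a smooth closed form.

\begin{lemma}\label{lemSplit}
On a neighbourhood $U$ of any point $x_0$ there is a flat decomposition $V=\bigoplus_pV_p$, indexed by the clusters at $x_0$ and orthogonal for all $\|\cdot\|_x$, $x\in U$, such that:
\begin{enumerate}
\item the logarithm of the norm of a flat generator of $\det V_p$ has differential $\xi_p$;
\item for $0\neq v\in V_p$, the change of $\log\|v\|$ along a smooth path $\gamma$ in $U$ lies between $\int\min_{i\in p}\xi_i(\dot\gamma)$ and $\int\max_{i\in p}\xi_i(\dot\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a small coordinate ball $B$ around $x_0$. Choose a vector $w_0$, an open convex cone $\mathcal C\ni w_0$ and an ordering of the clusters such that, on $B$, we have $\xi_i(w)>\xi_j(w)$ whenever $w\in\mathcal C$ and $i$ is in an earlier cluster than $j$. Fix $l$, let $r$ be the number of sheets in the first $l$ clusters, and let $S$ be a primitive of the sum of the corresponding $\xi_i$. We claim that
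\begin{equation}\label{eqGrowth}
\max_{0\neq b\in\Lambda^rV}\frac{\|b\|_z}{\|b\|_x}=e^{S(z)-S(x)}\qquad\text{if }x,z\in B\text{ and }z-x\in\mathcal C .
\end{equation}
By continuity we may assume that the segment $[x,z]$ misses $\Sigma$. Along it, $\log\|b\|-S$ is locally the maximum of a constant (possibly $-\infty$) and finitely many strictly decreasing functions. So it is non-increasing, and if it is constant on an initial interval then it is constant throughout. The latter happens for the product of the first $r$ vectors of a local orthogonal basis at $x$. This proves \eqref{eqGrowth}.

Let $x_\pm=x_0\pm tw_0\in B$ with $t>0$, and let $U=\{x\in B: x-x_-,\ x_+-x\in\mathcal C\}$. Choose a common orthogonal basis $b_1,\dots,b_N$ for the norms at $x_\pm$, ordered by decreasing ratio $\|b_i\|_{x_+}/\|b_i\|_{x_-}$. Put $b=b_1\wedge\dots\wedge b_r$ and $b'=b_{r+1}\wedge\dots\wedge b_N$. Then $b$ realises the maximum in \eqref{eqGrowth} for $(x_-,x_+)$. Applying \eqref{eqGrowth} to $(x_-,x)$ and $(x,x_+)$ gives
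\[
\|b\|_x=e^{S(x)-S(x_-)}\|b\|_{x_-}\qquad(x\in U).
\]
Reversing $\mathcal C$ gives the same formula for $b'$, with a primitive $S'$ of the sum of the remaining $\xi_i$. It also holds for $b\wedge b'$, with $S+S'$. Hence $\|b\wedge b'\|_x=\|b\|_x\|b'\|_x$ on $U$. By Cramer's rule, the subspaces defined by $b$ and $b'$ are orthogonal. This holds for every $l$, so the spans $V_p$ of consecutive blocks of the $b_i$ are orthogonal and satisfy (1).

Let $v$ lie in the $l$-th summand, and let $x\notin\Sigma$ be a point where $\log\|v\|$ is differentiable. Its differential at $x$ is one of the $\xi_i$. Write $b=v\wedge b''$ with $\|b\|_x=\|v\|_x\|b''\|_x$. Near $x$ we have $\|b\|\leq\|v\|\|b''\|$, and in the direction $w_0$ the growth rate of $\log\|b''\|$ is at most the sum of the $r-1$ largest numbers $\xi_j(w_0)$. So $i$ belongs to one of the first $l$ clusters. Reversing $\mathcal C$ shows that it belongs to the $l$-th. Now (2) follows by integrating along almost all small translates of $\gamma$ and using continuity.
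\end{proof}

Consequently, if $T\neq0$ is a flat linear map from a summand $V_q$ to a summand $V'_p$ of two such decompositions, then
\begin{equation}\label{eqHom}
\log\|T\|_{\gamma(1)}-\log\|T\|_{\gamma(0)}\ \geq\ \int_0^1\min_{i\in p,\,j\in q}(\xi_i-\xi_j)(\dot\gamma).
\end{equation}

\section{Maps from the spectral variety to the circle}\label{secCircle}

\begin{definition}
A function or closed one-form on $L$ is \textit{basic} if, near each point of $L$, it is pulled back from a smooth function or closed one-form on an open subset of $X$.
\end{definition}

Every class in $H^1(L;\RR)$ has a basic representative: apply the usual passage from \v Cech cocycles to forms, using a fine cover of $L$ by clusters and a partition of unity pulled back from $X$. We fix basic forms $\beta^1,\dots,\beta^b$ representing a basis of the lattice $H^1(L;\ZZ)$.

Let $\lambda$ be the tautological holomorphic one-form on $T^*X$; on the $i$-th sheet it equals $\alpha_i$. As $L$ is Lagrangian and locally contractible, integration of $\lambda$ along subanalytic paths gives continuous local primitives $f$ on $L$, and a class $[\im\lambda]\in H^1(L;\RR)$. The primitives are holomorphic on the normalisation, hence subanalytic. If $\alpha_i(x)$ and $\alpha_j(x)$ are close, the difference $g_{ij}=f_i-f_j$ is well defined, and it vanishes where $\alpha_i=\alpha_j$.

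Our first task is to make $\im\lambda$ basic without changing much the hyperplanes $\ker\im(\alpha_i-\alpha_j)$. We use standard properties of subanalytic sets, for which see \cite{DrM}.

\begin{lemma}\label{lemCutoff}
For every $\kappa>0$ there is a continuous function $\phi:L\to\RR$ such that the local functions $u=\im f+\phi$ are basic and $\beta=du$ satisfies
\begin{equation}\label{eqCR}
|(\beta_i-\beta_j)(w)|\leq\kappa\,|\alpha_i-\alpha_j|\,|w|\qquad\text{whenever }\im(\alpha_i-\alpha_j)(w)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Call a continuous function $\phi$ \textit{admissible} if $u=\im f+\phi$ has the following properties.
\begin{enumerate}
\item Near each $x_0\in X$, the average of $u$ over each cluster at $x_0$ is smooth.
\item The differential of $u$, defined where the number of distinct sheets is maximal, extends to a continuous map $\beta:L\to T^*X$.
\item Near each $x_0\in X$, we have $|u_i-u_j|\leq|g_{ij}|$ for $i,j$ in the same cluster at $x_0$.
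\end{enumerate}
The function $\phi=0$ is admissible and satisfies \eqref{eqCR}. We show by induction on $\dim Z$ that, for each closed subanalytic set $Z\subset X$ and each $\kappa>0$, some admissible $\phi$ satisfies \eqref{eqCR} and makes $u$ basic over a neighbourhood of $Z$. The case $Z=X$ is the lemma.

Embed $X$ real analytically in a Euclidean space, and in this proof use the Euclidean distance. Remove from $Z$ a closed subanalytic set $Z'$ of smaller dimension, so that $S=Z\setminus Z'$ is an analytic submanifold on which the number of distinct sheets is locally constant. The clusters at points of $S$ then define a partition of the sheets near $S$. After enlarging $Z'$, we may assume that near $S$
\begin{equation}\label{eqLoj}
|g_{ij}(x)|\leq C_1\dist(x,S)\,|\alpha_i(x)-\alpha_j(x)|\qquad\text{for $i,j$ in the same cluster,}
\end{equation}
where $C_1$ depends only on the metrics.

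To see this, fix $x_0\in S$ and consider the points $x$ whose nearest point on $S$ is $x_0$. If \eqref{eqLoj} failed for such points arbitrarily close to $x_0$, it would fail along a subanalytic arc in $L\times_XL$ starting over $x_0$. Along a short piece of this arc $|\alpha_i-\alpha_j|$ is non-decreasing, and the length of its projection up to $x$ is at most $2\dist(x,x_0)$. Integrating $dg_{ij}=\alpha_i-\alpha_j$ gives a contradiction. So \eqref{eqLoj} holds for these points up to some distance $r(x_0)>0$. The function $r$ can be taken subanalytic, and we add the closure of its set of discontinuities to $Z'$.

By induction, choose an admissible $\phi$ which satisfies \eqref{eqCR} with $\kappa/2$ and makes $u$ basic over an open set $W\supset Z'$. Let $\chi_0:X\to[0,1]$ be smooth, supported away from $Z'$, and equal to $1$ near the compact set $Z\setminus W$. For small $\delta>0$, let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$, zero on $[\delta,\infty)$, and such that $|t\vartheta'(t)|\leq\delta$. Put
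\[
\chi=\chi_0\cdot\vartheta(\dist(\cdot,S)),\qquad u'=u-\chi\,(u-\bar u),
\]
where $\bar u$ is the average over clusters along $S$. Then $u'$ is admissible, and it is basic both over $W$ and near $Z\setminus W$.

For $i,j$ in the same cluster, (3) and \eqref{eqLoj} give $|u_i-u_j|\,|d\chi|=O(\delta)|\alpha_i-\alpha_j|$. Hence
\[
\beta'_i-\beta'_j=(1-\chi)(\beta_i-\beta_j)+O(\delta)|\alpha_i-\alpha_j| ,
\]
and these pairs satisfy \eqref{eqCR} for small $\delta$. The same estimate and (2) show that $\beta'\to\beta$ uniformly as $\delta\to0$. For $i,j$ in different clusters, $|\alpha_i-\alpha_j|$ is bounded below on the support of $\chi$, uniformly in $\delta$. So these pairs satisfy \eqref{eqCR} for small $\delta$ as well.
\end{proof}

For a basic closed form $\beta$ put $\Omega_\beta=\sum_i\beta_i\wedge\xi_i$. Near any point this equals $\sum_p\beta_p\wedge\xi_p$, where $\beta_p$ is the common value on the cluster $p$. So $\Omega_\beta$ is a smooth closed two-form on $X$. For $\beta$ as in Lemma \ref{lemCutoff} we have
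\begin{equation}\label{eqOmega}
\Omega_\beta=-\omega_\rho+d\Big(\sum_i\phi_i\,\xi_i\Big).
\end{equation}
This is clear off the branch locus of $L\to X$. It holds on $X$ in the sense of currents, because the forms involved are bounded and the branch locus has real codimension at least two.

\begin{proposition}\label{propCircle}
Let $M\geq1$ and $\eta>0$. There are an integer $n\geq1$, real numbers $\tau_k$ with $|\tau_k|\leq\eta$, and a basic map $y:L\to\RR/\ZZ$ such that:
\begin{enumerate}
\item $[\Omega_{dy}]=-n[\omega_\rho]-\sum_k\tau_k[\Omega_{\beta^k}]$ in $H^2(X;\RR)$;
\item whenever $\alpha_i(x)\neq\alpha_j(x)$, there is $w\in T_xX$ with $(\xi_i-\xi_j)(w)>M\,|(dy_i-dy_j)(w)|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since the $\beta^k$ are basic and $L$ is compact, $\beta^k_i=\beta^k_j$ whenever $|\alpha_i-\alpha_j|$ is small enough. So $\sum_k|\beta^k_i-\beta^k_j|\leq C_2|\alpha_i-\alpha_j|$ for some $C_2$. Decrease $\eta$ so that $C_2\eta<1/(2M)$. By Dirichlet's approximation theorem there are $n\geq1$ and $|\tau_k|\leq\eta$ such that $n[\im\lambda]-\sum_k\tau_k[\beta^k]$ is integral. Take $\beta$ from Lemma \ref{lemCutoff} with $\kappa<1/(2nM)$, and let $y$ be a primitive of $n\beta-\sum_k\tau_k\beta^k$ modulo $\ZZ$.

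Then (1) follows from \eqref{eqOmega}. For (2), use complex linearity to choose a unit vector $w$ with $(\alpha_i-\alpha_j)(w)=|\alpha_i-\alpha_j|$, and apply \eqref{eqCR}.
\end{proof}

\section{Splittings controlled over the circle}\label{secControl}

Fix $M$ and $y$ as in Proposition \ref{propCircle}. All constants in this section may depend on them.

\subsection{Charts and frames}
Cover $X$ by finitely many small balls $U_a$, which we call \textit{charts}. We choose them so that the following hold on the concentric ball of four times the radius, for the clusters at the centre.
\begin{itemize}
\item There is a decomposition as in Lemma \ref{lemSplit}, with projections $\pi^a_p$.
\item On each cluster $p$, the map $y$ is given by a single smooth function $y_p$.
\item For $p\neq q$ there is a smooth vector field $w^a_{pq}$ such that
\begin{equation}\label{eqField}
(\xi_i-\xi_j)(w^a_{pq})\geq2+M\,|(dy_p-dy_q)(w^a_{pq})|\qquad(i\in p,\ j\in q).
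\end{equation}
\end{itemize}
Write $d_{pq}(x)\in[0,\frac12]$ for the distance between $y_p(x)$ and $y_q(x)$ in $\RR/\ZZ$.

Suppose that $U_b$ meets $U_a$ and that its radius is not larger. Then $U_b$ lies in the triple of $U_a$. Each $b$-cluster lies in an $a$-cluster, because this is true at the centre of $U_b$. We say that $b$ is \textit{finer} than $a$.

If the $b$-cluster $q$ is not contained in the $a$-cluster $\bar p$, then $\pi^a_{\bar p}\pi^b_q$ has norm at most $1$ near $\overline{U}_b$. By \eqref{eqHom} and \eqref{eqField}, its norm is zero or increases strictly in some direction at every point of $\overline U_b$. So it is less than $1$ on $\overline U_b$. Hence there is $0<\eps\leq1$ such that, for all such $a$ and $b$,
\begin{equation}\label{eqGap}
\Big\|\pi^a_{\bar p}-\sum_{q\subset\bar p}\pi^b_q\Big\|_x\leq e^{-\eps}\qquad(x\in U_b).
\end{equation}

\begin{definition}
A \textit{frame} $P$ assigns to each point $x$ and each chart $U_a\ni x$ a family of projections $P^a_p(x)$ which decompose $V$ as a direct sum. We require that the projections for a chart are the corresponding sums of those for a finer chart, and that
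\begin{equation}\label{eqFrame}
\|P^a_p(x)-\pi^a_p\|_x\leq e^{-\eps}.
\end{equation}
No continuity in $x$ is required. We omit $a$ when it is understood.
\end{definition}

By \eqref{eqGap}, using the finest chart at each point gives a frame. For any frame, the operator $\sum_pP_p(x)\pi_p$ carries $V_p$ to the image of $P_p(x)$, and it is within $e^{-\eps}$ of the identity for $\|\cdot\|_x$. It is thus an isometry of $\|\cdot\|_z$ whenever $2C_0\dist(x,z)<\eps$. On this ball, within the chart, the decomposition $P(x)$ is orthogonal and satisfies \eqref{eqHom}.

\begin{proposition}\label{propControl}
There are a frame $P$ and $\delta>0$ such that
\[
\|P_p(x')P_q(x)\|_x\leq e^{-Md_{pq}(x)}
\]
whenever $x,x'$ lie in a common chart and $\dist(x,x')\leq\delta$.
\end{proposition}

We will reach the exponent $M$ in finitely many steps. In each step, the $(p,q)$-component of the decomposition at $x$ is replaced by the one found a fixed distance away in the direction $w_{pq}$. Transporting back to $x$ shrinks all errors by a fixed factor.

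\subsection{Weighted norms}
For a frame $P$ and $0\leq\mu\leq M$ put
\[
|T|_{x,\mu}=\max_{p,q}\ \|P_p(x)\,T\,P_q(x)\|_x\ e^{\mu d_{pq}(x)} .
\]
This is a submultiplicative ultrametric norm on $\operatorname{End}V$, and it does not depend on the chart. It equals $\|T\|_x$ if $T$ commutes with the projections $P_p(x)$ of some chart. We will repeatedly use the following observation. If $Q$ is another decomposition with $|Q_p-P_p(x)|_{x,\mu}<1$ for all $p$, then
\begin{equation}\label{eqConj}
A=\sum_pQ_pP_p(x)\quad\text{satisfies}\quad Q_p=AP_p(x)A^{-1},\quad |A-1|_{x,\mu}\leq\max_p|Q_p-P_p(x)|_{x,\mu}.
\end{equation}
In particular, $Q$ and $P(x)$ define the same weighted norm.

Put $C=1+2C_0+2M\max|dy|$ and $R=1+\max|w^a_{pq}|$. In a chart containing $x$, call $w\in T_xX$ \textit{good for $(p,q)$} if $|w|\leq R$ and
\[
(\xi_i-\xi_j)(w)\geq1+M\,|(dy_p-dy_q)(w)|\qquad(i\in p,\ j\in q).
\]
These vectors form a convex set. Choose $h>0$ such that $100\,CRh\leq\eps$ and every ball of radius $3Rh$ lies in a chart. By \eqref{eqHom} and uniform continuity, we may also assume the following. If the chart contains $B(x,2Rh)$, the vector $w$ is good for $(p,q)$, and $z=\exp_x(hw)$, then for all $0\leq\mu\leq M$
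\begin{equation}\label{eqUp}
|T|_{x,\mu}\leq e^{-h/2}\,\|T\|_z\,e^{\mu d_{pq}(z)}\qquad\text{whenever }T=P_p(x)TP_q(x).
\end{equation}
Finally choose $0<\delta\leq h$ so small that, if $\dist(x,x')\leq\delta$ and $x'\in U_a$, then $\exp_{x'}(hw^a_{pq}(x'))=\exp_x(hw')$ with $w'$ good for $(p,q)$ at $x$. This is possible because of the margin in \eqref{eqField}.

We say that a frame has \textit{property $(\mu)$} if
\begin{equation}\label{eqMu}
|P_p(x')-P_p(x)|_{x,\mu}\leq e^{C\delta-\eps}
\end{equation}
for all $p$, whenever $x,x'$ lie in a common chart and $\dist(x,x')\leq\delta$. By \eqref{eqFrame}, every frame has property $(0)$.

For given $x$ and $x'$ it suffices to check \eqref{eqMu} in one chart. Indeed, it passes to coarser charts by summing. To pass to a finer chart $b$, let $A$ be the operator \eqref{eqConj} which conjugates the coarse projections at $x$ to those at $x'$. Then $A^{-1}P^b_q(x')A-P^b_q(x)$ commutes with the coarse projections at $x$. Its weighted norm therefore equals its ordinary norm, which is at most $e^{C\delta-\eps}$ by property $(0)$. As $|A-1|_{x,\mu}\leq e^{C\delta-\eps}$, this gives \eqref{eqMu} for $b$.

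\subsection{The inductive step}

\begin{lemma}\label{lemStep}
If some frame has property $(\mu)$, then some frame has property $(\mu')$, where $\mu'=\min(\mu+h,M)$.
\end{lemma}

\begin{proof}
Let $P$ have property $(\mu)$. For each $x$ choose a chart $a(x)$ containing $B(x,3Rh)$. In this chart put
\[
z_{pq}(x)=\exp_x\big(hw^{a(x)}_{pq}(x)\big),\qquad u(x)=\sum_{p\neq q}P_p(x)\,P_q(z_{pq}(x))\,P_q(x).
\]
The summand of $u(x)$ indexed by $(p,q)$ equals
\[
P_p(x)\big(P_q(z_{pq}(x))-\pi_q\big)P_q(x)+P_p(x)\big(\pi_q-P_q(x)\big)P_q(x).
\]
By \eqref{eqFrame}, and \eqref{eqUp} with exponent $0$, we get $\|u(x)\|_x\leq e^{-\eps}$. So conjugating all projections at $x$ by $1+u(x)$ defines a frame $P'$. We will show that it has property $(\mu')$.

Fix $x,x'$ with $\dist(x,x')\leq\delta$. We work in the finer of the charts $a(x)$ and $a(x')$, which contains $B=B(x,2Rh)$. Write $P_p=P_p(x)$, $|\cdot|=|\cdot|_{x,\mu}$ and $T_{pq}=P_pTP_q$. Call $T$ \textit{small} if $|T|\leq e^{-9\eps/10}$, and write $T\equiv T'$ if $|T-T'|\leq e^{-3\eps/2}$. A product of two small operators is $\equiv0$.

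\smallskip
\textit{Step 1: $P_p(z)-P_p$ is small for all $z\in B$.} Join $x$ to $z$ by steps of length at most $\delta$ inside $B$. If the claim holds at one point $z_1$ of this chain, then \eqref{eqConj} gives $|\cdot|\leq e^{2CRh}|\cdot|_{z_1,\mu}$. By \eqref{eqMu}, the increment to the next point has norm at most $e^{2CRh+C\delta-\eps}$, so it is small. The ultrametric inequality completes the induction.

It follows that $u(x)$ and $u(x')$ are small. For a decomposition $Q$ with all $Q_p-P_p$ small, put $\Phi(Q)=\sum_{p\neq q}P_pQ_qP_q$. This is the off-diagonal part of the operator $A$ in \eqref{eqConj}, so
\begin{equation}\label{eqLin}
Q_m\equiv P_m+[\Phi(Q),P_m]\qquad\text{for all }m.
\end{equation}
We abbreviate $\Phi(P(z))$ to $\Phi(z)$.

\smallskip
\textit{Step 2: if $w,w'$ are good for $(p,q)$, and $z=\exp_x(hw)$, $z'=\exp_x(hw')$, then}
\begin{equation}\label{eqGain}
\big|(\Phi(z')-\Phi(z))_{pq}\big|\leq e^{C\delta-\eps-h/2}.
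\end{equation}
By convexity and the ultrametric inequality we may assume that $\dist(z,z')\leq\delta$. Let $\Delta=P_q(z')-P_q(z)$. By Step 1,
\[
(\Phi(z')-\Phi(z))_{pq}=P_p\Delta P_q\equiv P_p\big(P_p(z)\,\Delta\,P_q(z)\big)P_q .
\]
By \eqref{eqMu} at $z$, the last operator has $\|\cdot\|_z$-norm at most $e^{C\delta-\eps-\mu d_{pq}(z)}$. Now \eqref{eqUp} gives \eqref{eqGain}.

\smallskip
\textit{Step 3: comparison of $P'(x)$ and $P'(x')$.} Suppose first that $p$ and $q$ lie in different clusters of $a(x)$, and also in different clusters of $a(x')$. Let $z$ and $z'$ be the points used for these pairs of clusters in the definitions of $u(x)$ and $u(x')$. Both lie in $B$ and are of the form allowed in Step 2. Substituting \eqref{eqLin} in the definitions gives
\[
u(x)_{pq}\equiv\Phi(z)_{pq},\qquad u(x')_{pq}\equiv(\Phi(z')-\Phi(x'))_{pq}.
\]
Conjugating a decomposition by $1+u$, with $u$ small, changes $\Phi$ by the off-diagonal part of $u$, up to $\equiv$. Therefore
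\[
\big(\Phi(P'(x'))-\Phi(P'(x))\big)_{pq}\equiv\big(\Phi(x')+u(x')-u(x)\big)_{pq}\equiv(\Phi(z')-\Phi(z))_{pq}.
\]
By \eqref{eqLin} and \eqref{eqGain}, the $(p,q)$-component of $P'_m(x')-P'_m(x)$ has norm at most $e^{C\delta-\eps-h/2}$, for every $m$. Since $d_{pq}\leq\frac12$, replacing $\mu$ by $\mu'$ costs a factor of at most $e^{h/2}$.

For all other pairs $(p,q)$, including $p=q$, we have $d_{pq}(x)=0$. For these the required bound $e^{C\delta-\eps}$ follows from property $(0)$ for $P'$. Finally $|u(x)|_{x,\mu'}<1$, so $P$ and $P'$ define the same norm $|\cdot|_{x,\mu'}$. Hence $P'$ has property $(\mu')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propControl}]
Finitely many applications of Lemma \ref{lemStep} give a frame with property $(M)$. By \eqref{eqConj}, $P_p(x')=AP_p(x)A^{-1}$ with $|A-1|_{x,M}<1$. Thus
\[
\|P_p(x')P_q(x)\|_x=\|P_p(x)A^{-1}P_q(x)\|_x\leq e^{-Md_{pq}(x)}.\qedhere
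\]
\end{proof}

\section{Twisting over a sphere}\label{secSphere}

\subsection{The twisted transition maps}
We keep the notation of Section \ref{secControl}. Decrease $\delta$ so that each $y_p$ varies by less than $1/20$ over distances at most $\delta$. Note that $C\delta\leq\eps/100$.

Let $s$ be an indeterminate, let $\Bbbk=\FF(s)$, and extend $V$ and its norms to the field $F=\Bbbk((\varpi))\supset K$. In this field $|s|=1$. Let $t_p(x)\in[0,1)$ represent $y_p(x)$, and let $[t]$ denote the integer nearest to $t$, rounding half-integers down. For $\dist(x,x')\leq\delta$ define
\[
T(x',x)=\sum_{p,q}s^{[t_p(x')-t_q(x)]}\,P_p(x')P_q(x)\ \in\ \operatorname{End}(V_F).
\]
This does not depend on the chart. By \eqref{eqFrame},
\begin{equation}\label{eqFirst}
\Big\|T(x',x)-\sum_ps^{n_p(x',x)}\pi_p\Big\|_x\leq e^{-\eps/2},\qquad n_p(x',x)=[t_p(x')-t_p(x)].
\end{equation}
In particular $T(x',x)$ is an isometry of $\|\cdot\|_x$.

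If $x,x',x''$ are pairwise within distance $\delta$, then
\begin{equation}\label{eqCocycle}
\|T(x'',x')\,T(x',x)-T(x'',x)\|_x\leq e^{1-M/5}.
\end{equation}
Indeed, both terms are sums of the operators $P_p(x'')P_m(x')P_q(x)$ multiplied by powers of $s$. The two exponents agree if $t_p(x'')-t_m(x')$ and $t_m(x')-t_q(x)$ are both at distance less than $1/4$ from $\ZZ$. Otherwise $d_{pm}(x')$ or $d_{mq}(x)$ is at least $1/5$, and Proposition \ref{propControl} applies.

\subsection{Trivialisation over a sphere}
Let $\sigma:S^2\to X$ be smooth. Then $\sigma^*V$ is constant, so we have a family of norms $\|\cdot\|_z$, $z\in S^2$, on a single vector space. We write $z$ also for $\sigma(z)$.

\begin{lemma}\label{lemTriv}
There is a number $M_\sigma$, depending only on $\sigma$ and $C_0$, with the following property. If $M\geq M_\sigma$, then there are $A_z\in\GL(V_F)$, $z\in S^2$, such that, whenever $z,z'$ are close enough in $S^2$,
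\begin{equation}\label{eqTriv}
A_{z'}A_z^{-1}=(1+S)\sum_ps^{n_p(z',z)}\pi_p\qquad\text{with }\|S\|_z\leq e^{-\eps/2}.
\end{equation}
\end{lemma}

\begin{proof}
To a finely subdivided path $\gamma$ in $S^2$ we associate the product $T(\gamma)$ of the transition maps along it. Each factor is an isometry of the norm at its initial point. So $T(\gamma)$ and its inverse have norm at most $e^{C_0\ell}$ between the norms at the endpoints, where $\ell$ is the length of $\sigma\circ\gamma$. This bound does not depend on $M$, on $y$, or on the number of factors.

Choose a subdivided meridian $\gamma_z$ from the north pole to each $z$, and put $A_z=T(\gamma_z)$. For nearby $z,z'$, the paths $\gamma_z\cdot[z,z']$ and $\gamma_{z'}$ are homotopic through paths whose length is bounded by a universal constant. After subdividing the homotopy, we pass from one to the other by inserting or deleting one point at a time, through paths of bounded length. By \eqref{eqCocycle}, each move changes the product by an operator of norm at most $e^{C_3-M/5}$, with $C_3$ depending only on $\sigma$ and $C_0$. By the ultrametric inequality the number of moves is irrelevant. Hence
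\[
\|A_{z'}A_z^{-1}-T(z',z)\|_z\leq e^{C_4-M/5},
\]
with $C_4$ depending only on $\sigma$ and $C_0$. Take $M_\sigma=5(C_4+1)$ and use \eqref{eqFirst} together with $\eps\leq1$.
\end{proof}

\subsection{Determinant lines}
For $\Bbbk[[\varpi]]$-lattices $\Lambda,\Lambda'\subset V_F$ put
\[
D(\Lambda,\Lambda')=\det\nolimits_\Bbbk(\Lambda/\Lambda'')\otimes\det\nolimits_\Bbbk(\Lambda'/\Lambda'')^{-1},\qquad
\iota(\Lambda,\Lambda')=\dim_\Bbbk\Lambda/\Lambda''-\dim_\Bbbk\Lambda'/\Lambda'',
\]
where $\Lambda''$ is any lattice contained in both. The line $D(\Lambda,\Lambda')$ does not depend on $\Lambda''$. Up to sign, there are canonical isomorphisms
\[
D(\Lambda_1,\Lambda_2)\otimes D(\Lambda_2,\Lambda_3)\cong D(\Lambda_1,\Lambda_3),
\]
and they are compatible with the action of $\GL(V_F)$. Signs will play no role.

\begin{proposition}\label{propSphere}
If $M\geq M_\sigma$, then $\int_{S^2}\sigma^*\Omega_{dy}=0$.
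\end{proposition}

\begin{proof}
Triangulate $S^2$ so finely that the image of each triangle has diameter at most $\delta$ and \eqref{eqTriv} holds for adjacent vertices. For $c\in[0,1)$ and a vertex $z$, let
\[
\Lambda_z=\{v\in V_F:\|v\|_z\leq e^c\},\qquad \mathbf L_z=A_z^{-1}\Lambda_z .
\]
By \eqref{eqTriv}, we have $A_w\mathbf L_z=\Lambda_z$ for every vertex $w$ of a triangle containing $z$. Only finitely many lattices $\mathbf L_z$ occur as $z$ and $c$ vary. Choose a lattice $\Lambda_*$ contained in all of them, and a generator of $\det(\mathbf L/\Lambda_*)$ for each such lattice $\mathbf L$. Taking ratios gives generators $\mathbf m(z,z')$ of $D(\mathbf L_z,\mathbf L_{z'})$ with
\[
\mathbf m(z,z')\,\mathbf m(z',z'')=\pm\mathbf m(z,z'').
\]

Let $E$ be an oriented edge from $z$ to $z'$, and let $w$ be a vertex of a triangle containing $E$. The lattices $\Lambda_z$ and $\Lambda_{z'}$ are obtained from lattices in $V$ by extending scalars. So the $\Bbbk$-line $D(\Lambda_z,\Lambda_{z'})$ is defined over $\FF$. Let $\nu_w(E)\in\ZZ$ be the order at $s=0$ of $A_w\mathbf m(z,z')$ with respect to an $\FF$-rational generator. For a fixed vertex $w$ of a triangle, these numbers add up to zero around its boundary.

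Let $w'$ be another vertex of the same triangle. Then $\nu_{w'}(E)-\nu_w(E)$ is the order of the scalar by which $A_{w'}A_w^{-1}$ acts on $D(\Lambda_z,\Lambda_{z'})$. We compute it from \eqref{eqTriv}. The norms on the triangle differ by a factor of at most $e^{\eps/100}$, so $S$ maps $\Lambda_z+\Lambda_{z'}$ into $\Lambda_z\cap\Lambda_{z'}$. Thus $1+S$ acts trivially. Both lattices are direct sums of their intersections with the spaces $V_p\otimes F$. Writing $\iota_p$ for the relative index of the $p$-th summands, we obtain
\[
\nu_{w'}(E)-\nu_w(E)=\sum_pn_p(w',w)\,\iota_p .
\]
Choose a basis of $V_p$ which is orthogonal at both $z$ and $z'$. A basis vector with logarithmic norms $\psi$ and $\psi'$ contributes $\lceil\psi'-c\rceil-\lceil\psi-c\rceil$ to $\iota_p$. The average of this over $c$ is $\psi'-\psi$. By Lemma \ref{lemSplit}(1),
\[
\int_0^1\iota_p\,dc=\int_E\xi_p .
\]

Let $y^w_p$ be the continuous real lift of $y_p$ over the triangle with $y^w_p(w)=t_p(w)$. Then $y^{w'}_p-y^w_p=n_p(w',w)$. It follows that
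\[
\Theta(E)=\sum_p\int_Ey^w_p\,\xi_p-\int_0^1\nu_w(E)\,dc
\]
is the same for all vertices $w$ of the triangle. It does not depend on the chart, and taking $w=z$ shows that it is the same for both triangles containing $E$. It changes sign with the orientation of $E$.

For a triangle $\Delta$, we use one vertex $w$ for all three edges and apply Stokes' theorem:
\[
\sum_{E\subset\partial\Delta}\Theta(E)=\int_\Delta\sum_pdy_p\wedge\xi_p=\int_\Delta\sigma^*\Omega_{dy}.
\]
Summing over all triangles, the left hand sides cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmAsph}]
Fix a smooth map $\sigma:S^2\to X$ and $M\geq\max(1,M_\sigma)$. For any $\eta>0$, Propositions \ref{propCircle} and \ref{propSphere} give
\[
\big|\langle[\omega_\rho],\sigma\rangle\big|\leq\frac{\eta}{n}\sum_k\big|\langle[\Omega_{\beta^k}],\sigma\rangle\big| .
\]
The forms $\beta^k$ do not depend on $\eta$, and $n\geq1$. Hence $\langle[\omega_\rho],\sigma\rangle=0$. By Hopf's theorem, $H^2(\pi_1(X);\RR)$ injects into $H^2(X;\RR)$, with image the classes that vanish on $\pi_2(X)$.
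\end{proof}

\section{Consequences for K\"ahler groups}\label{secCons}

\begin{proof}[Proof of Corollary \ref{corHigher}]
For $j\leq r$, the continuous form $\omega_\rho^j$ is semipositive and not identically zero. Its product with the complementary power of a K\"ahler form therefore has positive integral. So $[\omega_\rho]^j\neq0$, and by Theorem \ref{thmAsph} this class is pulled back from $H^{2j}(\pi_1(X);\RR)$.
\end{proof}

We use two classical facts. A finitely generated linear torsion group is finite, by Schur's theorem and its analogue in positive characteristic. An element of infinite multiplicative order in a finitely generated field has absolute value different from $1$ under some embedding of that field into a local field \cite[Lemma 4.1]{Tits}.

\begin{lemma}\label{lemUnbdd}
Let $G$ be a finitely generated group, and suppose that $g\in G$ has infinite order under a linear representation in positive characteristic. Then there is an absolutely irreducible representation $\rho$ of $G$ over a local field of the same characteristic for which $\langle\rho(g)\rangle$ is unbounded.
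\end{lemma}

\begin{proof}
We may assume that the field is finitely generated, that it contains the eigenvalues of $g$, and that the composition factors are absolutely irreducible. Unipotent matrices have finite order in positive characteristic, so some eigenvalue of $g$ has infinite order. Embed the field into a local field so that this eigenvalue has absolute value different from $1$. Take a composition factor in which it occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
The image of the given representation contains an element of infinite order. So Lemma \ref{lemUnbdd} provides an unbounded representation $\rho$ to which Theorem \ref{thmAsph} applies. If all $\alpha_i$ vanished, the harmonic norm would be flat and $\rho$ would be bounded. Hence $r\geq1$ in Corollary \ref{corHigher}.
\end{proof}

For the last proof we need two further results.
\begin{itemize}
\item Simpson's Lefschetz theorem \cite{Sim}. Let $\alpha$ be a non-zero holomorphic one-form on a smooth projective variety $Y$ which is not pulled back from a curve. Then there is an abelian covering $Y'\to Y$ on which $\alpha$ has a primitive whose level sets are connected and have fundamental groups surjecting onto $\pi_1(Y')$.
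\item The Shafarevich morphism of Deng and Yamanoi \cite[Theorem A]{DY}. For a representation of $\pi_1(X)$ in positive characteristic, with $X$ projective, there is a morphism from $X$ onto a normal variety, with connected fibres, which contracts an irreducible subvariety exactly when the fundamental group of its normalisation has finite image.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmLow}]
Write $G=\pi_1(X)$ with $X$ smooth projective. We may assume $\dim X\geq2$. Let $\mathcal R$ be the collection of unbounded absolutely irreducible representations of $G$ over local fields of positive characteristic. It is non-empty by Lemma \ref{lemUnbdd}.

Let $\rho,\rho'\in\mathcal R$. By Theorem \ref{thmAsph} and the assumption $H^4(G;\RR)=0$, we have $[\omega_\rho]\cup[\omega_{\rho'}]=0$. By semipositivity, $\alpha_i\wedge\alpha'_j=0$ for all sheets $\alpha_i$ of $\rho$ and $\alpha'_j$ of $\rho'$.

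Fix $\rho\in\mathcal R$. Let $Y$ be a resolution of a component of its spectral variety other than the zero section, and let $\alpha\neq0$ be the pull-back of $\lambda$ to $Y$. The image $G_1$ of $\pi_1(Y)$ has finite index in $G$. Along a path in $Y$ which avoids the zeros of $\alpha$ and is tangent to $\ker\alpha$, all sheets of all $\rho'\in\mathcal R$ vanish. By Lemma \ref{lemSplit}, all the harmonic norms are constant along it. By Lemma \ref{lemUnbdd}, a loop of this kind has finite order in $G$.

We claim that $X$ is covered by divisors whose normalisations have fundamental groups with finite image in $G$. If $\alpha$ is pulled back from a curve, then the fundamental group of a general connected fibre has finitely generated torsion image. This image is finite, and the claim follows.

Otherwise, apply Simpson's theorem to a level set without critical points. It shows that $[G_1,G_1]$ is a torsion group. Since $G_1$ is not a torsion group, $b_1(G_1)>0$. As $H^4(G_1;\RR)=0$, the Albanese image of the corresponding finite cover of $X$ is a curve. The fundamental group of a general connected fibre has finite image in $G_1/[G_1,G_1]$. So its image in $G_1$ is torsion, hence finite, and the claim follows again.

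The Shafarevich morphism of a faithful representation of $G$ therefore maps $X$ onto a curve $Z$, and a general fibre has finite image in $G$. The orbifold exact sequence of this fibration exhibits $G$ as an extension of $\pi_1^{\mathrm{orb}}(Z)$ by a finite group. Since $G$ is finitely generated and linear, it is residually finite. Thus a finite index subgroup of $G$ embeds with finite index in the infinite group $\pi_1^{\mathrm{orb}}(Z)$, which is virtually a surface group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick and D. Toledo, \textit{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem{ADK} E. Arbarello, C. De Concini and V. Kac, \textit{The infinite wedge representation and the reciprocity law for algebraic curves}, Proc. Sympos. Pure Math. 49, Part 1, Amer. Math. Soc., 1989.

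\bibitem{BM} I. Biswas and M. Mj, \textit{Low dimensional projective groups}, arXiv:1203.4520.

\bibitem{DM} Y. Deng and C. Mese, \textit{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.

\bibitem{DY} Y. Deng and K. Yamanoi, \textit{Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications}, arXiv:2403.16199.

\bibitem{DrM} L. van den Dries and C. Miller, \textit{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem{EG} H. Esnault and M. Groechenig, \textit{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

\bibitem{Eys} P. Eyssidieux, \textit{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).

\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, \textit{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).

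\bibitem{GI} O. Goldman and N. Iwahori, \textit{The space of $\mathfrak p$-adic norms}, Acta Math. 109 (1963).

\bibitem{GS} M. Gromov and R. Schoen, \textit{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{Kat} L. Katzarkov, \textit{On the Shafarevich maps}, Proc. Sympos. Pure Math. 62, Part 2, Amer. Math. Soc., 1997.

\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \textit{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

\bibitem{Kli} B. Klingler, \textit{On the cohomology of K\"ahler groups}, arXiv:1005.2835.

\bibitem{KKM} B. Klingler, V. Koziarz and J. Maubon, \textit{On the second cohomology of K\"ahler groups}, Geom. Funct. Anal. 21 (2011).

\bibitem{Kol} J. Koll\'ar, \textit{Shafarevich maps and automorphic forms}, Princeton Univ. Press, 1995.

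\bibitem{KS} N. Korevaar and R. Schoen, \textit{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem{Rez} A. Reznikov, \textit{The structure of K\"ahler groups, I: second cohomology}, arXiv:math/9903023.

\bibitem{Sim} C. Simpson, \textit{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compositio Math. 87 (1993), 99--113.

\bibitem{SV} J. Solomon and M. Verbitsky, \textit{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compositio Math. 155 (2019).

\bibitem{Tits} J. Tits, \textit{Free subgroups in linear groups}, J. Algebra 20 (1972).

\end{thebibliography}

\end{document}
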